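# CONVERSE THEOREMS WITHOUT EXACT MODULARITY

Claude

*Autonomous unpublished manuscript*

**Abstract.** I prove that a Hecke eigenfunction which is modular only up to a suitably small error has the eigenvalues of an automorphic form on $GL(2)$. In every level, this gives a converse theorem for quantum modular forms, and a converse theorem of Hecke–Weil type in which the modular relations need only hold up to an arbitrarily small power saving. In level one, I classify the Hecke eigenforms among quantum modular forms with regular period function, for weights $k=0$ and $0<\operatorname{Re}k<2$. Apart from one elementary function, they are exactly the additively twisted $L$-values of holomorphic and Maass cusp forms. The general construction occupies §1, the converse theorems §2, and the classification §3.

## §0. Introduction

**0.1. Exact modularity.** Put $e(z)=e^{2\pi iz}$, and consider a series converging in the upper half-plane $H$:
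$$f(z)=\sum_{n\ge1}\lambda(n)n^{(w-1)/2}e(nz).\tag{0.1}$$
Hecke and Weil ([He], [W]) recognize modular forms of weight $w$ among such series by the functional equations of the twists of $\sum\lambda(n)n^{-s}$. Their hypotheses have since been relaxed in several directions. One may allow poles ([BK]), general gamma factors ([BFL], [KP]), or unspecified root numbers ([AK]). In all these theorems the functional equation remains an exact identity between meromorphic functions.

**0.2. Quantum modular forms.** Zagier ([Z]) proposed to study functions $f:\mathbf Q/\mathbf Z\to\mathbf C$ for which the *period function*
$$h(x)=f(x)-|x|^{-k}f(-1/x)\tag{0.2}$$
need not vanish, but extends to real $x\ne0$ with some continuity. Hecke operators act on such functions (cf. [Le]):
$$T_pf(x)=p^{-(k+1)/2}\sum_{b=0}^{p-1}f\Big(\frac{x+b}{p}\Big)+p^{(k-1)/2}f(px).\tag{0.3}$$

The basic eigenfunctions are the values at $s=(1-k)/2$ of the additive twists $\sum\lambda(n)e(nx)n^{-s}$ of automorphic $L$-series. When $k$ matches the spectral parameter of a Maass form, they belong to the theory of [LZ] and [Br]. For $k=0$, quantum modularity was established by Nordentoft ([N]) for holomorphic forms and by Drappeau and Nordentoft ([DN]) for Maass forms.

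The converse problem asks whether quantum modularity and the Hecke relations force automorphy. For smooth period functions, the answer is contained in [LZ] and [BLZ]: the weight then determines the Laplace eigenvalue. But the period functions of [DN] are in general only Hölder continuous, and all Laplace eigenvalues occur in the same weight. As far as I know, no converse was available in this generality.

**0.3. Results.** We prove three statements.

(i) Suppose that (0.1) has a degree two Euler product and satisfies the modular relations for $\Gamma_0(N)$ up to any power saving. Then its Hecke eigenvalues are automorphic (Theorem 2.1.1). No analytic continuation is assumed.

(ii) The same conclusion holds for Hecke eigenforms among regular quantum modular forms on $\Gamma_0(N)$, if $\operatorname{Re}k>0$ or $k=0$ (Theorem 2.3.1). No Fourier expansion and no bound for the eigenvalues are assumed. In level one, *regular* means:

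- for $\operatorname{Re}k>0$, the function $h$ is continuous on $\mathbf R\setminus\{0\}$ and $h(x)=O(|x|^{-\operatorname{Re}k/2})$;
- for $k=0$, the function $h$ is Hölder continuous on $\mathbf P^1(\mathbf R)$.

(iii) In level one, for $k=0$ or $0<\operatorname{Re}k<2$, each cuspidal eigenform contributes an eigenspace of dimension two, spanned by its additive twists. The only other eigenfunctions are the multiples of $a/q\mapsto q^k$ (Theorem 3.1.1).

Negative weights and theta multipliers are not treated. Period functions with stronger singularities are discussed only in Remark 3.5.

**0.4. The method.** The failure of modularity is recorded by a modular symbol with values in functions, that is, a pseudo-measure in the sense of [MaMar]. For period functions of complex weight, such symbols appear in [Ma2]. Using the continued fraction decomposition of [Ma1], we extend the symbol from cusps to almost all real end points. The extension gives an exactly invariant function on $SL(2,\mathbf R)$ with the same Hecke eigenvalues, and spectral theory applies to this function.

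Parts of the construction have close relatives. The function $f^*$ of 3.3 is essentially the one introduced by Bettin and Drappeau in [BD]. The cross ratio of 3.4 is familiar from the theory of Hölder cocycles in negative curvature ([L], [Ha]).

**0.5. A summary.** The dependence of the spectrum on the coefficients is as follows.

| Values of the symbol | Cusp forms which occur |
|---|---|
| polynomials of degree $\le w-2$ | holomorphic forms of weight $w$ |
| smooth functions of weight $2s$ | Maass forms with eigenvalue $s(1-s)$ |
| regular functions of one weight $k$, as in (iii) | all cusp forms |

## §1. Hölder symbols and automorphic functions

**1.1. A heuristic picture.** A periodic function on $G=SL(2,\mathbf R)$ can be transported from the cusp $\infty$ to an equivalent cusp $r$. This gives a function $F(r,g)$ which is invariant when the modular group acts on both arguments. Exact modularity means that $F$ does not depend on $r$.

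Suppose instead that the dependence on $r$ is continuous. Then $r$ may be taken real, and $g\mapsto F(g\infty,g)$ is exactly invariant. The precise construction below uses only the differences $F(r,g)-F(r',g)$, and replaces continuity by convergence almost everywhere.

**1.2. Preliminaries I: Hecke eigenfunctions.** Put
$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad S=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
A matrix $\alpha$ of positive determinant acts on $G$ and on $\mathbf R^2$ through $\alpha/\sqrt{\det\alpha}$.

Fix a Dirichlet character $\chi$ modulo $N$. Write $\Gamma=\Gamma_0(N)$ and $\Gamma(1)=SL(2,\mathbf Z)$. For a prime $p\nmid N$, let $\Delta_p$ be the set of integer matrices $\alpha=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of determinant $p$ with $N\mid c$. For $\alpha$ in $\Gamma$ or $\Delta_p$, put $\chi(\alpha)=\overline{\chi(a)}$. These matrices preserve the dense set of cusps $\mathcal C=\Gamma\infty$.

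A function $\Phi$ on a set on which these matrices act is *equivariant* if $\Phi(\gamma y)=\chi(\gamma)\Phi(y)$ for $\gamma\in\Gamma$. In this case the function
$$T_p\Phi(y)=p^{-1/2}\sum_{\alpha\in\Gamma\backslash\Delta_p}\chi(\alpha)^{-1}\Phi(\alpha y)\tag{1.1}$$
is again equivariant. As representatives one may take $\left(\begin{smallmatrix}1&b\\0&p\end{smallmatrix}\right)$, $0\le b<p$, and $\left(\begin{smallmatrix}p&0\\0&1\end{smallmatrix}\right)$. All of them fix $\infty$.

Call a system $(\lambda_p)_{p\nmid N}$ *cuspidal* if it consists of the normalized eigenvalues of a holomorphic or Maass cuspidal newform of level dividing $N$. Call it *Eisenstein* if
$$\lambda_p=\chi_1(p)p^{\nu}+\chi_2(p)p^{-\nu}$$
for some $\nu\in\mathbf C$ and characters $\chi_1,\chi_2$ modulo $N$. In either case call it *automorphic*.

**1.2.1. Lemma.** *Let $\Phi\neq0$ be a continuous equivariant function on $G$ with $T_p\Phi=\lambda_p\Phi$ for all $p\nmid N$. Then $(\lambda_p)$ is automorphic.*

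**Proof.** For $\sigma\in\Gamma(1)$, the function $\Phi_\sigma(g)=\Phi(\sigma g)$ depends only on $\sigma\bmod N$. Extend the notation to $\sigma\in GL(2,\mathbf Z/N)$ by $\Phi_{\operatorname{diag}(1,d)\sigma}=\Phi_\sigma$.

Let $\beta$ run over $\left(\begin{smallmatrix}1&Nb\\0&p\end{smallmatrix}\right)$, $0\le b<p$, and $\left(\begin{smallmatrix}p&0\\0&1\end{smallmatrix}\right)$. Given $\sigma\in\Gamma(1)$, choose $\sigma_\beta\in\Gamma(1)$ congruent to $\operatorname{diag}(1,p)\sigma\beta^{-1}$ modulo $N$. The matrices $\sigma_\beta\beta\sigma^{-1}$ represent $\Gamma\backslash\Delta_p$, and $\chi$ is trivial on them. Hence
$$\sqrt p\,\lambda_p\Phi_\sigma(g)=\sum_\beta\Phi_{\sigma\beta^{-1}}(\beta g).\tag{1.2}$$

Fix one $p$. Let $M(Y)$ be the maximum of all $|\Phi_\sigma(g)|$ for $p^{-2}\le\operatorname{Im}gi\le Y$. It is finite by periodicity. Solving (1.2) for the term $\beta=\operatorname{diag}(p,1)$, we get
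$$M(pY)\le(\sqrt p\,|\lambda_p|+p)M(Y),\qquad Y\ge1.$$
Thus $\Phi$ has moderate growth. Consider its constant terms $C_\sigma(g)=N^{-1}\int_0^N\Phi_\sigma(n(x)g)\,dx$.

*Case 1: all $C_\sigma$ vanish.* A suitable right convolution of $\Phi$ with a function in $C_c^\infty(G)$ is nonzero. It has the same eigenvalues, uniform moderate growth, and vanishing constant terms. It is therefore rapidly decreasing, and lies in the cuspidal part of $L^2(\Gamma\backslash G,\chi)$ ([Bo]). This space is a discrete sum of Hecke eigenspaces, so $(\lambda_p)$ is cuspidal.

*Case 2: some $C_\sigma(g_0)\ne0$.* Expand
$$(d_1,d_2)\mapsto C_{\sigma\operatorname{diag}(d_1,d_2)}(a(e^t)g_0)$$
in characters of $((\mathbf Z/N)^*)^2$. By (1.2), a nonzero component $C(t)$ satisfies
$$\lambda_pC(t)=\chi_1(p)p^{-1/2}C(t+\log p)+\chi_2(p)p^{1/2}C(t-\log p)$$
for all $p\nmid N$ and fixed $\chi_1,\chi_2$. The continuous solutions of this system form a nonzero closed translation invariant subspace of $C(\mathbf R)$. By Schwartz's theorem ([Sch]), every such subspace contains an exponential. Writing it as $e^{(1/2+\nu)t}$, we see that $(\lambda_p)$ is Eisenstein. ∎

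**1.3. Preliminaries II: radial convergence.** For cusps $r=a/c$ and $r'=b/d$ in lowest terms, put $D(r,r')=|ad-bc|$. Pairs with bounded $D$ form finitely many $\Gamma$-orbits.

A *primitive segment* is an arc $[\sigma]=\sigma[0,\infty]$ with $\sigma\in\Gamma(1)$. Every point of $\mathbf P^1(\mathbf R)$ has arbitrarily small neighbourhoods consisting of one or two primitive segments. With $T=n(1)$ and $T'$ its transpose, we have $[\sigma]=[\sigma T]\cup[\sigma T']$. An irrational $\xi\in[\sigma]$ thus determines a sequence
$$\sigma_0=\sigma,\qquad \sigma_{n+1}\in\{\sigma_nT,\ \sigma_nT'\},\qquad \xi\in[\sigma_n],\tag{1.3}$$
and these segments shrink to $\xi$.

Since $\mathcal C$ is dense and $\Gamma$ has finite index, there is a finite set $E$ of positive rationals such that $\sigma E$ meets $\mathcal C$ for every $\sigma$. Choose points $\rho(\sigma)\in\sigma E\cap\mathcal C$. They satisfy $\rho(\sigma)\in[\sigma]$.

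We say that $r_j\in\mathcal C$ tend to an irrational $\xi$ *radially* if $r_j\to\xi$ and $r_j=\tau_ju_j$, where:

- the $u_j$ lie in a finite subset of $\mathbf P^1(\mathbf Q)$;
- $\tau_j\in\Gamma(1)$, and $\tau_ji\to\xi$ within bounded hyperbolic distance of a geodesic ray ending at $\xi$.

**1.3.1. Lemma.** *Let $\xi$ and $\sigma_n$ be as in (1.3).*

*(a) A subsequence of $\rho(\sigma_n)$ tends to $\xi$ radially.*

*(b) If $r_j\to\xi$ radially, there are $n_j\to\infty$ such that $D(r_j,\rho(\sigma_{n_j}))$ is bounded.*

*(c) If $r_j\to\xi$ radially and $\alpha$ lies in $\Gamma$ or $\Delta_p$, then $\alpha r_j\to\alpha\xi$ radially.*

**Proof.** A ray to $\xi$ eventually runs through the Farey triangles between the geodesics $\sigma_n(i\mathbf R_+)$ and $\sigma_{n+1}(i\mathbf R_+)$. In a Farey triangle, the points within a given distance of the orbit $\Gamma(1)i$ form a compact set. So a point far along the ray and within bounded distance of this orbit is within bounded distance of some $\sigma_ni$.

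The ray contains arbitrarily distant such points, because $\xi$ is not a cusp. This gives (a). In (b), it follows that $\sigma_{n_j}^{-1}\tau_j$ stays in a finite set for suitable $n_j\to\infty$, which bounds $D$. For (c), write $\alpha\tau_j=\tau_j'\beta_j$ with $\tau_j'\in\Gamma(1)$ and $\beta_j$ in a finite set. Then $\alpha r_j=\tau'_j(\beta_ju_j)$, and $\tau_j'i$ is within bounded distance of $\alpha\tau_ji$. ∎

**1.4. Hölder symbols.** Fix a bounded open interval $U\subset\mathbf R$. A *symbol over $U$* is a function $\mu(r,r';g)$, defined for $g\in G$ and $r,r'\in\mathcal C\cap gU$. We require that it be continuous in $g$, equivariant for the action on all three arguments, and additive:
$$\mu(r,r';g)+\mu(r',r'';g)=\mu(r,r'';g).$$
We call it a *Hölder symbol* if, for some $\delta>0$ and constants $C(r,r')$,
$$|\mu(r,r';g)|\le C(r,r')\,|g^{-1}r-g^{-1}r'|^\delta.\tag{1.4}$$
By equivariance, one constant serves for all pairs with a given bound on $D(r,r')$.

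**1.4.1. Lemma.** *Let $\mu$ be a Hölder symbol, $g\in G$, and $r'\in\mathcal C\cap gU$.*

*(a) For almost all $\xi\in gU$, the values $\mu(r_j,r';g)$ have one and the same limit $\mu(\xi,r';g)$ for all sequences $r_j$ tending to $\xi$ radially. This limit is locally integrable in $\xi$.*

*(b) If the limit agrees almost everywhere with a continuous function on $gU$, that function takes the value $\mu(r,r';g)$ at every $r\in\mathcal C\cap gU$.*

*(c) For $\psi\in C_c(U)$ with $\int\psi=0$, the integral*
$$\Phi_\psi(g)=\int_U\mu(gt,r';g)\psi(t)\,dt\tag{1.5}$$
*is independent of $r'$ and continuous on $G$.*

**Proof.** (a) Transport Lebesgue measure from $U$ to $gU$. For $[\sigma]\subset gU$, let $\ell(\sigma)$ be the measure of $[\sigma]$. On $[\sigma]$, consider the step functions $m_n(\xi)=\mu(\rho(\sigma_n),r';g)$. The cusps $\rho(\sigma_n)$ and $\rho(\sigma_{n+1})$ lie in $[\sigma_n]$ and have bounded $D$. Therefore
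$$|m_{n+1}(\xi)-m_n(\xi)|\le C\ell(\sigma_n)^\delta.$$

Let $K$ be the ratio of the largest and smallest values of the derivative of $t\mapsto g^{-1}\sigma T'^{-1}t$ on $[0,1]$. When $\omega$ runs over the words in $T,T'$, the segments $[T'\omega]$ run over the Farey intervals in $[0,1]$. Such an interval is determined by the ordered pair $(c,d)$ of denominators of its ends, and has length $1/cd$. Consequently
$$\sum_{n\ge0}\int_{[\sigma]}|m_{n+1}-m_n|\le C\sum_\omega\ell(\sigma\omega)^{1+\delta}\le C\zeta(1+\delta)^2\big(K\ell(\sigma)\big)^{1+\delta}.\tag{1.6}$$
Hence $m_n$ converges almost everywhere and in $L^1$. If $r_j\to\xi$ radially, then $\mu(r_j,\rho(\sigma_{n_j});g)\to0$ by Lemma 1.3.1(b) and (1.4). This proves (a).

(b) Write $r=\tau\infty$ with $\tau\in\Gamma(1)$. Apply (1.6) to $\sigma=\tau T^mT'$, so that $[\sigma]=\tau[m,m+1]$. As $m\to\infty$, these segments shrink to $r$ and $K\to1$. So the mean value of $\mu(\xi,r';g)$ on $[\sigma]$ differs from $\mu(\rho(\sigma),r';g)$ by $O(\ell(\sigma)^\delta)$. Moreover, $D(r,\rho(\sigma))$ is bounded, so that $\mu(\rho(\sigma),r;g)\to0$. The mean values therefore tend to $\mu(r,r';g)$.

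(c) Changing $r'$ changes $\mu(gt,r';g)$ by a constant. For $g$ near a given $g_0$, we can keep $r'$ fixed and cover $g(\operatorname{supp}\psi)$ by a fixed finite set of non-overlapping primitive segments inside $gU$. With $m_n$ in place of its limit, (1.5) is continuous in $g$. The tails of the series (1.6) tend to zero uniformly near $g_0$. ∎

**1.5. Eigenvalues of Hölder symbols.** We now combine the two lemmas.

**1.5.1. Theorem.** *If $\mu\ne0$ is a Hölder symbol and $T_p\mu=\lambda_p\mu$ for all $p\nmid N$, then $(\lambda_p)$ is automorphic.*

**Proof.** By Lemma 1.3.1(a) and (c), the equivariance of $\mu$ and the relations $T_p\mu=\lambda_p\mu$ pass to radial limits, for each $g$ and almost all $\xi$. So every $\Phi_\psi$ is a continuous equivariant function with $T_p\Phi_\psi=\lambda_p\Phi_\psi$.

Suppose that all $\Phi_\psi$ vanish. Then each function $\mu(\cdot,r';g)$ is constant almost everywhere. By Lemma 1.4.1(b), $\mu(r,r';g)=\mu(r',r';g)=0$, contrary to the hypothesis. Thus Lemma 1.2.1 applies to some $\Phi_\psi$. ∎

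## §2. Two converse theorems in arbitrary level

**2.1. Modular relations with an error term.** For $g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in G$, $z=gi=x+iy$, and $r\in\mathbf R$, a direct calculation gives
$$|g^{-1}r-g^{-1}\infty|=\frac1{|C(A-rC)|}\ \ge\ \frac{y}{|z-r|}.\tag{2.1}$$
Let $w\ge1$ be an integer with $\chi(-1)=(-1)^w$, and put $(f|\gamma)(z)=(cz+d)^{-w}f(\gamma z)$.

**2.1.1. Theorem.** *Let $f\ne0$ be a series (0.1) converging in $H$. Assume that, formally,*
$$\sum_{n\ge1}\frac{\lambda(n)}{n^s}=\sum_{n\mid N^\infty}\frac{\lambda(n)}{n^s}\ \prod_{p\nmid N}\big(1-\lambda_pp^{-s}+\chi(p)p^{-2s}\big)^{-1}.$$
*Assume also that there is $\delta>0$ such that, for every $\gamma\in\Gamma_0(N)$ with $c\neq0$,*
$$y^{w/2}\,\big|(f|\gamma)(z)-\chi(d)f(z)\big|\ll_\gamma\Big(\frac{y}{|cz+d|}\Big)^\delta,\qquad z\in H.\tag{2.2}$$
*Then $(\lambda_p)$ is automorphic.*

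**Proof.** Put $F(\infty,g)=(f|g)(i)$. By periodicity and the parity condition, this extends uniquely to an equivariant function $F$ on $\mathcal C\times G$. The Euler product gives
$$\lambda(pn)+\chi(p)\lambda(n/p)=\lambda_p\lambda(n).$$
This says that $T_pF=\lambda_pF$ at the cusp $\infty$. By equivariance, the same holds at all cusps in $\mathcal C$.

Define $\mu(r,r';g)=F(r,g)-F(r',g)$, over $U=(1,2)$. Every pair of distinct cusps in $\mathcal C$ is equivalent to a pair $(\infty,\gamma^{-1}\infty)$. For this pair, $|\mu|$ is the left side of (2.2) at $z=gi$. By (2.1), $\mu$ is a Hölder symbol. If $\mu\ne0$, apply Theorem 1.5.1.

If $\mu=0$, each $f|\gamma-\chi(d)f$ vanishes on a nonempty open set, and hence identically. Then Lemma 1.2.1 applies to $F(\infty,\cdot)$. ∎

**2.2. The archimedean type is arbitrary.** One cannot conclude in Theorem 2.1.1 that $f$ itself is modular. To explain this, we recall some standard facts on the Kirillov model (see [JL], [BH], [J]).

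Take a cuspidal newform with normalized coefficients $\lambda(n)$. Together with its reflection, it generates a subspace $\pi\subset L^2(\Gamma\backslash G,\chi)$, which is the restriction of an irreducible representation of $GL(2,\mathbf R)$. A smooth vector $\varphi\in\pi$ is bounded and rapidly decreasing at the cusps, and so are its derivatives. It has an expansion
$$\varphi(n(x)a(y))=\sum_{m\ne0}\frac{\lambda(|m|)}{\sqrt{|m|}}\,W(my)\,e(mx).\tag{2.3}$$
Every $W\in C_c^\infty(\mathbf R^*)$ occurs. On bounded sets of such $W$, the bounds for $\varphi$ and its derivatives are uniform.

**2.2.1. Proposition.** *Let $\lambda(n)$ come from any cuspidal newform of level $N$ and character $\chi$, holomorphic or Maass. Then (0.1) satisfies (2.2) with $\delta=1/3$, for every $w\ge1$ with $\chi(-1)=(-1)^w$.*

**Proof.** A dyadic partition of unity gives
$$y^{w/2}e^{-2\pi y}=\sum_{j\in\mathbf Z}2^{-|j|/2}W_j(2^{-j}y),\qquad y>0,$$
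where the $W_j$ form a bounded set of smooth functions supported in $[1/2,2]$. Let $\varphi_j$ be the corresponding vectors, and put
$$\Psi(g)=\sum_j2^{-|j|/2}\varphi_j(ga(2^{-j})).$$
This function is bounded and equivariant, and $\Psi(n(x)a(y))=y^{w/2}f(z)$. For a rotation $\kappa$,
$$|\Psi(g\kappa)-\Psi(g)|\ll\sum_j2^{-|j|/2}\min(1,2^{|j|}\|\kappa-1\|)\ll\|\kappa-1\|^{1/3}.$$

Write $\gamma n(x)a(y)=g'\kappa$, where $g'=n(x')a(y')$ and $\kappa$ has bottom row $(\sin\theta,\cos\theta)$, with $\theta=\arg(cz+d)$. The left side of (2.2) equals $|e^{-iw\theta}\Psi(g')-\Psi(g'\kappa)|$. Since $\Psi(-g)=(-1)^w\Psi(g)$, this is $O(|\sin\theta|^{1/3})$. Finally, $|\sin\theta|=|c|y/|cz+d|$. ∎

**2.3. Quantum modular forms of level $N$.** Write $\chi(-1)=(-1)^\varepsilon$. Assume either that $\operatorname{Re}k>0$, or that $k=0$ and $\varepsilon=0$. For a function $f$ of period one on $\mathcal C\setminus\{\infty\}$ and $\gamma\in\Gamma$ with $c\ne0$, put
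$$h_\gamma(x)=f(x)-\overline{\chi(d)}\,\operatorname{sgn}(cx+d)^\varepsilon\,|cx+d|^{-k}f(\gamma x).$$
Call $f$ a *regular quantum modular form of weight $k$* if the following holds for all such $\gamma$.

- If $\operatorname{Re}k>0$: the function $h_\gamma$ extends continuously to $\mathbf R\setminus\{-d/c\}$, and $h_\gamma(x)\ll_\gamma|cx+d|^{-\operatorname{Re}k/2}$.
- If $k=0$: the function $h_\gamma$ extends to a Hölder function on $\mathbf P^1(\mathbf R)$, with an exponent $\delta$ independent of $\gamma$.

The operator $T_p$ is given by (0.3), with the last term multiplied by $\chi(p)$.

**2.3.1. Theorem.** *Let $f\ne0$ be a regular quantum modular form with $T_pf=\lambda_pf$ for all $p\nmid N$. Then $(\lambda_p)$ is automorphic.*

**Proof.** *Step 1: the symbol.* For a nonzero column $v\in\mathbf R^2$, write $[v]=v_1/v_2$. Put
$$F(\infty,v)=\operatorname{sgn}(v_2)^\varepsilon|v_2|^{-k}f([v]).$$
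Extend $F$ equivariantly to all pairs $(r,v)$ with $r,[v]\in\mathcal C$ and $r\ne[v]$. As before, $T_pF=\lambda_pF$. Put
$$\mu(r,r')(v)=F(r,v)-F(r',v).\tag{2.4}$$
Then $\mu(\infty,\gamma^{-1}\infty)(x,1)=h_\gamma(x)$. So (2.4) extends continuously to all $v$ with $[v]\ne r,r'$. Additivity, equivariance and the Hecke relations persist.

Suppose that all functions (2.4) vanish. Then $F$ is a nonzero equivariant homogeneous function of $v$ alone, determined by its value at $v_\infty=(1,0)^t$. Evaluating (1.1) there gives
$$\lambda_p=p^{(k+1)/2}+\chi(p)p^{-(k+1)/2},$$
which is Eisenstein. From now on we exclude this case.

*Step 2: $\operatorname{Re}k>0$.* Put $\mu(r,r';g)=\mu(r,r')(gv_\infty)$. In the notation of (2.1),
$$|\mu(\infty,r;g)|\ll|C|^{-\operatorname{Re}k}\,|A/C-r|^{-\operatorname{Re}k/2}=|g^{-1}r-g^{-1}\infty|^{\operatorname{Re}k/2}.\tag{2.5}$$
So we have a Hölder symbol over any $U$. It is nonzero: given distinct points $r,r',x$, there is $g$ with $g\infty=x$ and $r,r'\in gU$. Apply Theorem 1.5.1.

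*Step 3: $k=0$.* Now (2.4) is a function on $\mathbf P^1(\mathbf R)$. Let $U$ have compact closure in $(0,\infty)$, and put
$$\mu(r,r';g)=\mu(r,r')(g\infty)-\mu(r,r')(g0).\tag{2.6}$$
Let $\operatorname{dist}\le1$ denote the chordal distance. Invariance of the cross ratio gives
$$\operatorname{dist}(r,r')\operatorname{dist}(g\infty,g0)\le\frac{|g^{-1}r-g^{-1}r'|}{|g^{-1}r'|}.$$
Hence (2.6) is a Hölder symbol.

Suppose that some $\mu(r,r')$ is not constant. Then it takes different values at arbitrarily close points $x,x'$ of a compact arc avoiding $r,r'$. Choose $g$ with $\{g\infty,g0\}=\{x,x'\}$ such that $g^{-1}r$ and $g^{-1}r'$ are positive. Their ratio is close to one, so replacing $g$ by some $ga(y)$ puts both in $U$. Thus (2.6) is nonzero, and Theorem 1.5.1 applies.

If all $\mu(r,r')$ are constant, then $\gamma\mapsto\mu(\gamma\infty,\infty)$ defines a Hecke eigenclass in $H^1(\Gamma,\chi)$. If this class is nonzero, its eigenvalues are those of a modular form of weight two, by the Eichler–Shimura theorem. Otherwise $\mu(r,r')=b(r)-b(r')$ for an equivariant function $b$ on $\mathcal C$. Such functions form a line, on which $T_p$ acts by $p^{1/2}+\chi(p)p^{-1/2}$. ∎

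## §3. The eigenforms of level one

**3.1. Additive twists.** From now on $N=1$. It then suffices to check regularity for the single function (0.2). Indeed, $\mu(r,r')$ is a sum of translates of $h$ along any chain of Farey neighbours from $r$ to $r'$. The chain can be chosen without repetitions and avoiding any prescribed third point, since a vertex can be bypassed through its neighbours. So the only singularities of $\mu(r,r')$ are those of the first term at $r$ and of the last term at $r'$.

For a cuspidal eigenform of level one, let $\gamma^+(s)$ and $\gamma^-(s)$ be the gamma factors of its twists by even and odd characters. For $x\in\mathbf Q$, put
$$\Lambda^+(s,x)=\gamma^+(s)\sum_{n\ge1}\frac{\lambda(n)\cos2\pi nx}{n^s},\qquad\Lambda^-(s,x)=\gamma^-(s)\sum_{n\ge1}\frac{\lambda(n)\sin2\pi nx}{n^s}.$$
These functions are entire in $s$. By (2.3) and the archimedean theory of zeta integrals ([JL], [J]), every smooth $\varphi\in\pi$ satisfies
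$$\int_0^\infty\varphi(n(x)a(y))\,y^{s-1/2}\frac{dy}y=E^+(s)\Lambda^+(s,x)+E^-(s)\Lambda^-(s,x)\tag{3.1}$$
with entire $E^\pm$. All pairs of constants occur as $(E^+,E^-)$.

**3.1.1. Theorem.** *Let $k=0$ or $0<\operatorname{Re}k<2$. The regular quantum modular forms of level one and weight $k$ which are eigenfunctions of all $T_p$ are precisely the multiples of $a/q\mapsto q^k$ (for $a/q$ in lowest terms, $q>0$) and the functions*
$$f(x)=c_+\Lambda^+\Big(\frac{1-k}2,x\Big)+c_-\Lambda^-\Big(\frac{1-k}2,x\Big)\tag{3.2}$$
*attached to holomorphic or Maass cuspidal eigenforms of level one. For each such eigenform, the functions (3.2) form a space of dimension two.*

By Euclid's algorithm, $h=0$ exactly for the multiples of $q^k$. These have Eisenstein eigenvalues. In 3.2 we construct the spaces (3.2). In 3.3 and 3.4 we show that $h\ne0$ forces cuspidal eigenvalues, and that each eigenspace of symbols has dimension at most two. Together these facts prove the theorem.

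**3.2. Existence.** *Step 1: geodesic integrals.* For $r\ne[v]$, let $g_{v,r}\in G$ have first column $v$ and send $0$ to $r$. For a smooth $\varphi\in\pi$ and cusps $r,[v]$, put
$$F(r,v)=\int_0^\infty\varphi(g_{v,r}a(y))\,y^{k/2}\frac{dy}y.$$
This is an equivariant Hecke eigenfunction, homogeneous of degree $-k$ in $v$. For $v=(x,1)^t$ we have $g_{v,\infty}=n(x)S$. So the corresponding function on $\mathbf Q$ is
$$f(x)=\int_0^\infty\varphi(n(x)a(y)S)\,y^{-k/2}\frac{dy}y.$$
By (3.1), we obtain exactly the functions (3.2).

Write $g=g_{v,r}$ and $g_{v,r'}=gn(u)$. Then
$$\mu(r,r')(v)=\int_0^\infty\big[\varphi(ga(y))-\varphi(ga(y)n(u/y))\big]\,y^{k/2}\frac{dy}y,\tag{3.3}$$
and the bracket is $O(\min(1,|u|/y))$. For $h(x)=\mu(\infty,0)(x,1)$ we have $u=1/x$.

*Step 2: $0<\operatorname{Re}k<2$.* The integral (3.3) converges for all real $[v]\ne r,r'$. It is continuous and is $O(|u|^{\operatorname{Re}k/2})$. So $f$ is regular.

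For $v=v_\infty$ we have $g_{v,r}=n(r)$. Thus $r\mapsto\mu(r,0)(v_\infty)$ extends to a continuous periodic function. Its Fourier coefficients of index $\pm1$ are $\int_0^\infty W(\pm y)y^{k/2}\,dy/y$. These two numbers can be prescribed arbitrarily, so the dimension is two.

*Step 3: regularity for $k=0$.* Since $h(-1/x)=-h(x)$, it suffices to consider $|x|\ge1$. Denote the bracket in (3.3) by $P(x,y)$. With $n^-$ the transpose of $n$, we have
$$P(x,y)=\varphi(n(x)Sa(y))-\varphi(a(t)n^-(t/x)),\qquad t=x^2y.$$
For $y\ge1/|x|$, rapid decrease of the derivatives of $\varphi$ gives $P\ll\min(1,y^2)/(|x|y)$. For $y\le1/|x|$, the first term is $O(y^2)$, and the second differs from $\varphi(a(t))$ by $O(t|x|^{-1}\min(1,t^{-2}))$. Therefore
$$h(x)=-\int_0^\infty\varphi(a(t))\frac{dt}t+O(1/|x|).$$

We also have $P\ll\min(1/y,x^2y)$ and $\partial P/\partial x\ll1+y$. Hence $|h(x)-h(x')|\ll|x|\,|x-x'|^{1/2}$ for $|x-x'|\le1$. Combining the two estimates, with $\eta=|1/x-1/x'|$ and $|x|\le|x'|$, we get
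$$|h(x)-h(x')|\ll\min(|x|^{-1},\,x^2\eta^{1/2})\le\eta^{1/6}.$$

*Step 4: independence for $k=0$.* Put $\varphi_1(g)=\varphi(gS)$, with Kirillov function $W_1$, and
$$J(x,Y)=\int_Y^\infty\varphi_1(n(x)a(y))\frac{dy}y,\qquad 0<Y<1.$$
Choose $a/q$ in lowest terms with $q\le Y^{-1/2}$ and $|qx-a|\le Y^{1/2}$. For $y\ge q^{-2}$, replacing $x$ by $a/q$ changes $\varphi_1$ by $O(1/(q^2y))$. For $Y\le y\le q^{-2}$, the point $x+iy$ has height $\gg\min(y/Y,1/(q^2y))$ in the cusp $a/q$. For $y\le q^{-2}$, the point $a/q+iy$ has height $1/(q^2y)$ there. Hence
$$J(x,Y)=f(a/q)+O(1).$$

If $f=0$, then $J$ is bounded. Apply Parseval's formula in $x$ and let $Y\to0$. Since $\sum|\lambda(n)|^2/n$ diverges by Rankin–Selberg theory, both integrals $\int_0^\infty W_1(\pm y)\,dy/y$ must vanish. This means that $c_+=c_-=0$.

**3.3. Completeness for $0<\operatorname{Re}k<2$.** Let $f$ be a regular eigenform with symbol $\mu$. Define $\lambda(n)$ by the Euler product of $(\lambda_p)$, and put $\delta=\operatorname{Re}k/2$. Lemma 1.4.1, with $g$ upper triangular, gives a function
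$$f^*(\xi)=\mu(\xi,0)(v_\infty),$$
defined almost everywhere on $\mathbf R$. The convergents $p_j/q_j$ of $\xi\in(0,1)$ tend to it radially, so (2.5) gives
$$f^*(\xi)\ll\sum_{j\ge1}(q_jq_{j-1})^{-\delta}\ll|\xi|^\delta.$$
The same bound holds on $(-1,0)$. Since $f^*(\xi+1)-f^*(\xi)$ is constant, $f^*(\xi)\ll|\xi|^\delta+|\xi|$ everywhere.

The derivative of $f^*$ is a periodic distribution $\sum c_ne(n\xi)$. The Hecke relation at $v_\infty$ reads
$$\lambda_pc_n=p^{(k-1)/2}c_{pn}+p^{(1-k)/2}c_{n/p}.$$
It follows that $c_{\pm n}=c_{\pm1}\lambda(n)n^{(1-k)/2}$ for $n\ge1$.

Suppose that $c_1=c_{-1}=0$. By Lemma 1.4.1(b), $\mu(r,r')(v_\infty)=c_0(r-r')$. Equivariance and (2.1) now give
$$|h(a/q)|=|c_0|\,q^{\operatorname{Re}k-2}\,|a/q|^{-1}.$$
Letting $q\to\infty$ and using continuity, we get $h=0$. Thus $(c_1,c_{-1})$ determines the symbol, and each eigenspace has dimension at most two.

Suppose next that $h\neq0$, and choose a sign with $c_{\pm1}\ne0$. For $V\in C_c^\infty(0,\infty)$ and $X\ge1$,
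$$\Big|\sum_{n\ge1}c_{\pm n}V(n/X)\Big|\le X^2\int_{\mathbf R}|f^*(\xi)|\,|\widehat V'(\pm X\xi)|\,d\xi\ll X^{1-\delta}.$$
Taking Mellin transforms, we see that $\sum\lambda(n)n^{-s}$ continues holomorphically to $\operatorname{Re}s>1/2$. For an Eisenstein system this series is $\zeta(s-\nu)\zeta(s+\nu)$, where we may take $\operatorname{Re}\nu\ge0$, and it has a pole at $1+\nu$. By Theorem 2.3.1, the system is therefore cuspidal.

**3.4. Completeness for $k=0$.** Let $f$ be a regular eigenform, and put
$$\beta(r,r';x,x')=\mu(r,r')(x)-\mu(r,r')(x').$$

*Step 1: a uniform bound.* Let $I,J$ be disjoint closed arcs. We claim that $\beta$ is bounded for rational $r,r'\in gI$ and real $x,x'\in gJ$, uniformly in $g\in G$.

By invariance we may take $r'=\infty$ and $r\ne r'$. The cross ratio $(x-r)/(x'-r)$ then lies in a compact subset of $(0,\infty)$ depending only on $I,J$. Put $\eta=|x-r|$.

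Let $p_j/q_j$ be the convergents of $r$. Let $\tau_j\in\Gamma$ send $(\infty,0)$ to $(p_j/q_j,\,p_{j-1}/q_{j-1})$. Then $\mu(r,\infty)(x)=\sum_jh(\tau_j^{-1}x)$. The point $z_j=\tau_ji$ satisfies $\operatorname{Im}z_j\asymp q_j^{-2}$ and $|z_j-r|\ll q_j^{-2}$. Therefore
$$\operatorname{dist}(\tau_j^{-1}x,\tau_j^{-1}x')=\frac{|x-x'|\operatorname{Im}z_j}{|x-z_j|\,|x'-z_j|}\ll\min\Big(\eta q_j^2,\frac1{\eta q_j^2}\Big).$$
Since $q_{j+2}\ge2q_j$ and $h$ is Hölder, the claim follows.

The same series, formed with the convergents of an irrational $\xi\in gI$, computes the radial limit $\beta(\xi,r';x,x')$. This limit satisfies the same bound and is continuous in $x$.

*Step 2: an invariant distribution.* The space $X$ of ordered pairs of distinct points of $\mathbf P^1(\mathbf R)$ is $G/A$, where $A$ is the diagonal subgroup. For a test function $\Theta$ supported inside $I\times J$, put
$$\mathcal D(\Theta)=\iint\beta(\xi,r';x,x')\,d_\xi d_x\Theta,\qquad r'\in I\cap\mathbf P^1(\mathbf Q),\quad x'\in J.$$
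This does not depend on $r',x'$. The local definitions therefore combine into a $\Gamma$-invariant distribution $\mathcal D$ on $X$.

Suppose that $\mathcal D$ is $G$-invariant. Then it is a multiple of $d\xi\,dx/(\xi-x)^2$. Integrating and applying Lemma 1.4.1(b) to (2.6), we find that $\beta$ is a constant multiple of the logarithm of the cross ratio, whenever the pairs $(r,r')$ and $(x,x')$ do not separate each other. In particular, $h(x)-h(x')=c\log(x/x')$ on each half-line. Boundedness gives $c=0$, and continuity makes $h$ constant. Since $h(-1/x)=-h(x)$, we get $h=0$.

Thus the map $\mu\mapsto\mathcal D$ is injective, and $\mathcal D$ is not $G$-invariant when $h\ne0$.

*Step 3: multiplicity.* For $\Theta\in C_c^\infty(X)$, the function $g\mapsto\mathcal D(\Theta\circ g^{-1})$ is $\Gamma$-invariant and has eigenvalues $\lambda_p$. It is bounded by Step 1. So $\mathcal D$ defines, and is determined by, a continuous $G$-map
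$$C_c^\infty(G/A)\longrightarrow L^2(\Gamma\backslash G)\tag{3.4}$$
with values in the eigenspace of $(\lambda_p)$.

The continuous spectrum contains no Hecke eigenvector, since $T_p$ acts there as multiplication by $p^{it}+p^{-it}$. By Step 2, if $h\ne0$ the image of (3.4) does not consist of constants. Hence $(\lambda_p)$ is cuspidal. By the multiplicity one theorems, its eigenspace is a single representation $\pi$.

The adjoint of (3.4) sends smooth vectors to smooth functions on $G/A$. Evaluation at the base point gives an $A$-invariant continuous functional on the smooth vectors of $\pi$, and this functional determines the map. For each character of the subgroup $\{\operatorname{diag}(t,1)\}$ of $GL(2,\mathbf R)$, the continuous functionals transforming by that character form a space of dimension at most one ([AGS]). Only the characters $1$ and $\operatorname{sgn}$ are trivial for $t>0$. The eigenspace of symbols therefore has dimension at most two.

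Theorem 3.1.1 is proved. ∎

**3.5. Remark.** The regularity condition excludes the Estermann function, whose period function is unbounded. Singularities of power type can be treated directly. Suppose that $f$ is a Hecke eigenfunction, that $h$ is continuous on $\mathbf R\setminus\{0\}$, and that
$$h(x)=(c+o(1))\,x^z(\log x)^m\quad(x\to+\infty),\qquad c\ne0,\quad\operatorname{Re}z>-\operatorname{Re}k.$$
We have $\mu(\infty,b/p)=h+\mu(0,b/p)$, and the last term is continuous at $v_\infty$. So the Hecke relation for $\mu(\infty,0)$ gives $T_ph=\lambda_ph+O(x^{-\operatorname{Re}k})$, with $T_p$ as in (0.3). Comparing leading terms, we obtain the Eisenstein system $\lambda_p=p^\nu+p^{-\nu}$ with $\nu=z+(k-1)/2$.

## References

[AK] S. Agarwal, M. Krishnamurthy. *A converse theorem for GL(2) over global fields without root numbers.* arXiv:2611.02217.

[AGS] A. Aizenbud, D. Gourevitch, E. Sayag. *$(GL_{n+1}(F),GL_n(F))$ is a Gelfand pair for any local field $F$.* Compos. Math., 144 (2008).

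[BD] S. Bettin, S. Drappeau. *On quantum modular forms of non-zero weights.* arXiv:2210.07854.

[BH] V. Blomer, G. Harcos. *The spectral decomposition of shifted convolution sums.* Duke Math. J., 144 (2008).

[BFL] A. Booker, M. Farmer, M. Lee. *An extension of Venkatesh's converse theorem to the Selberg class.* arXiv:2207.00451.

[BK] A. Booker, M. Krishnamurthy. *Weil's converse theorem with poles.* Int. Math. Res. Notices (2014).

[Bo] A. Borel. *Automorphic forms on $SL_2(\mathbf R)$.* Cambridge Univ. Press, 1997.

[Br] R. Bruggeman. *Quantum Maass forms.* In: The Conference on L-Functions, World Scientific, 2007.

[BLZ] R. Bruggeman, J. Lewis, D. Zagier. *Period functions for Maass wave forms and cohomology.* Mem. Amer. Math. Soc., 237 (2015).

[DN] S. Drappeau, A. C. Nordentoft. *Central values of additive twists of Maaß form L-series.* arXiv:2208.14346.

[Ha] U. Hamenstädt. *Cocycles, Hausdorff measures and cross ratios.* Ergodic Theory Dynam. Systems, 17 (1997).

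[He] E. Hecke. *Über die Bestimmung Dirichletscher Reihen durch ihre Funktionalgleichung.* Math. Ann., 112 (1936).

[J] H. Jacquet. *Archimedean Rankin–Selberg integrals.* Contemp. Math., 489 (2009).

[JL] H. Jacquet, R. Langlands. *Automorphic forms on GL(2).* Lecture Notes in Math., 114, Springer, 1970.

[KP] J. Kaczorowski, A. Perelli. *Classification of L-functions of degree 2 and conductor 1.* arXiv:2009.12329.

[L] F. Ledrappier. *Structure au bord des variétés à courbure négative.* Sémin. Théor. Spectr. Géom., 13 (1995).

[Le] S. Lee. *Quantum modular forms and Hecke operators.* arXiv:1706.05824.

[LZ] J. Lewis, D. Zagier. *Period functions for Maass wave forms. I.* Ann. of Math., 153 (2001), 191–258.

[Ma1] Yu. Manin. *Parabolic points and zeta-functions of modular curves.* Math. USSR Izvestija, 6 (1972), 19–64.

[Ma2] Yu. Manin. *Remarks on modular symbols for Maass wave forms.* Algebra Number Theory, 4 (2010).

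[MaMar] Yu. Manin, M. Marcolli. *Modular shadows and the Lévy–Mellin ∞-adic transform.* arXiv:math/0703718.

[N] A. C. Nordentoft. *A note on additive twists, reciprocity laws and quantum modular forms.* Ramanujan J., 56 (2021).

[Sch] L. Schwartz. *Théorie générale des fonctions moyenne-périodiques.* Ann. of Math., 48 (1947).

[W] A. Weil. *Über die Bestimmung Dirichletscher Reihen durch Funktionalgleichungen.* Math. Ann., 168 (1967).

[Z] D. Zagier. *Quantum modular forms.* In: Quanta of Maths, Clay Math. Proc., 11 (2010).
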